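\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\prob}{\mathbb P}
\newcommand{\expec}{\mathbb E}
\newcommand{\whp}{{\bf whp}}
\newcommand{\vep}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\li}{li}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\sgn}{sgn}

\title{Diameters in preferential attachment models\\ up to an additive constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider affine preferential attachment (PA-) models with $t$ vertices and $m\ge2$ edges per vertex. For every power-law exponent $\tau>2$, we prove that with high probability the diameter lies within a fixed constant of an explicit sequence. Previously only its leading term was known.

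For $\tau>3$ the sequence is $\log_\nu t+\frac12\log_\nu\log t+2\log_m\log t$, where $\nu$ is the growth rate of the local limit. For $\tau=3$, which is the Barab\'asi--Albert model, it is $a^{-1}\li(a\log t)+2\log_m\log t-\log\log\log t$, where $1/a=\log\frac{m+1}{m-1}$. For $\tau\in(2,3)$ the known leading term needs no correction. The proof also locates typical distances up to tight fluctuations, which is new for $\tau\ge3$.
\end{abstract}

\section{Introduction}

Barab\'asi and Albert \cite{BA} proposed preferential attachment as a mechanism behind the power-law degrees of real networks. If each new vertex brings $m$ edges, whose end points are chosen proportionally to the degree plus a constant $\delta>-m$, then the power-law exponent is $\tau=3+\delta/m$. Dommers, van der Hofstad and Hooghiemstra \cite{DHH} showed that, for $m\ge2$, the diameter of the graph with $t$ vertices has order $\log t$ when $\tau>3$ and order $\log\log t$ when $\tau\in(2,3)$. The leading term is now known for all $\tau>2$, through \cite{BR,CGH,HZ,DGLZ}. Here we find all the terms of the diameter that tend to infinity.

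We write $G=G_{m,\delta}(t)$ for the graph, whose vertex set is $[t]=\{1,\dots,t\}$. We treat the three models of \cite{DHH}, and a fourth one that is used in \cite{HZ,DGLZ}.
\begin{itemize}
\item[(a)] For $m=1$, begin with one vertex carrying a loop. Each new vertex attaches to an earlier vertex with weight equal to its degree plus $\delta$, or to itself with weight $1+\delta$. For $m\ge2$, take $G_{1,\delta/m}(mt)$ and merge consecutive groups of $m$ vertices.
\item[(b)] This is as (a), except that the process with $m=1$ begins with a double edge and a new vertex cannot attach to itself.
\item[(c)] Begin with two vertices joined by $2m$ edges. The $m$ edges of a new vertex choose earlier vertices independently, with weights equal to degree plus $\delta$.
\item[(d)] Begin with two vertices joined by $m_0\in\{m,2m\}$ edges. The $m$ edges of a new vertex choose earlier vertices one after another, with weights equal to degree plus $\delta$, and degrees are updated after each edge.
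\end{itemize}

\subsection{Sharp bounds on the diameter and on typical distances}

Let $\li(x)=\int_2^x dy/\log y$ and $a=1/\log\frac{m+1}{m-1}$. For $\delta>0$, let
\begin{equation}
\nu=\frac{2m(m+\delta)+2\sqrt{m(m-1)(m+\delta)(m+\delta+1)}}{\delta}.
\end{equation}
This is the growth rate of the local limit \cite{HHR}, and $\nu>m$. Define
\begin{equation}
d_t=\begin{cases}
\log_\nu t+\frac12\log_\nu\log t+2\log_m\log t,&\delta>0,\\[3pt]
a^{-1}\li(a\log t)+2\log_m\log t-\log\log\log t,&\delta=0,\\[3pt]
\dfrac{4\log\log t}{|\log(\tau-2)|}+2\log_m\log t,&\delta<0.
\end{cases}
\end{equation}
As usual, \whp\ means with probability tending to one as $t\to\infty$.

\begin{theorem}[The diameter up to an additive constant]\label{thm:diam}
Let $m\ge2$ and $\delta>-m$. There is a constant $C=C(m,\delta)$ such that, in each of the models {\rm(a)--(d)}, \whp\ the graph is connected and
\[
|\diam(G_{m,\delta}(t))-d_t|\le C.
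\]
\end{theorem}

The centering of the typical distance is
\begin{equation}
\ell_t=\begin{cases}
\log_\nu t+\frac32\log_\nu\log t,&\delta>0,\\[3pt]
a^{-1}\li(a\log t)-\log\log\log t,&\delta=0,\\[3pt]
4\log\log t/|\log(\tau-2)|,&\delta<0.
\end{cases}
\end{equation}

\begin{theorem}[Tightness of typical distances]\label{thm:typ}
Let $m\ge2$ and $\delta>-m$, and let $o_1,o_2$ be independent uniform vertices. In models {\rm(a), (b)} and {\rm(d)},
\[
\lim_{C\to\infty}\limsup_{t\to\infty}\prob\big(|\dist_G(o_1,o_2)-\ell_t|>C\big)=0.
\]
\end{theorem}

Thus, up to a tight error, the diameter exceeds the typical distance by $2\log_m\log t$ when $\delta\le0$, and by $2\log_m\log t-\log_\nu\log t$ when $\delta>0$. We do not prove Theorem~\ref{thm:typ} for model (c), and we do not compute the constant in Theorem~\ref{thm:diam}. We expect the following.

\begin{conjecture}[Two-point concentration]
For $m\ge2$ and $\delta>0$, there are integers $k_t$ such that \whp\ the diameter is $k_t$ or $k_t+1$.
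\end{conjecture}

\subsection{Discussion of earlier work and of the method}

For $\delta>0$, van der Hofstad and Zhu \cite{HZ} proved that typical distances are $(1+o(1))\log_\nu t$. Du, Gong, Li and Zhu \cite{DGLZ} deduced the same asymptotics for the diameter. They predicted a gap of order $\log\log t$ between the two, which our theorems confirm, with its constant. For $\delta=0$, Bollob\'as and Riordan \cite{BR} proved that the diameter is $(1+o(1))\log t/\log\log t$. For $\delta<0$, Caravenna, Garavaglia and van der Hofstad \cite{CGH} proved that it is $(1+o(1))d_t$. In that regime the leading term of the typical distance is due to \cite{DHH,DMM}, and its tightness to Jorritsma and Komj\'athy \cite{JK}. So Theorem~\ref{thm:typ} is new only for $\delta\ge0$. Trees ($m=1$) behave differently, and their diameter was found up to a tight error by Pain and S\'enizergues \cite{PS}.

The terms of $d_t$ can be read as follows. The neighborhoods of the worst vertices are $m$-ary trees until they contain about $\log t$ vertices, which costs $\log_m\log t$ steps at each end. It remains to join two sets of about $\log t$ vertices with polynomially small failure probability. For $\delta>0$ this takes $\log_\nu\log t$ fewer steps than joining two typical vertices, just as in random regular graphs \cite{BF}. The factor $\frac32$ in $\ell_t$ arises because the logarithmic ages along a path form an excursion of a centered random walk.

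Several ideas are borrowed. Pendant $m$-ary trees and young vertices used as connectors come from \cite{DHH,CGH}. First moments truncated by a barrier come from \cite{DMM}, and path counting in the P\'olya urn representation from \cite{HZ}. Growing all neighborhoods before joining them is the strategy of \cite{CGH,DGLZ}. What we add are path counts that are sharp up to constant factors, and two arguments that turn them into bounds on the diameter at the cost of boundedly many steps.

Section~\ref{sec:paths} contains the path counts. The lower bounds are proved in Section~\ref{sec:lower} and the upper bounds in Section~\ref{sec:upper}. Four technical lemmas are proved in the appendix.

\section{Path probabilities in PA-models}\label{sec:paths}

Throughout, $t$ is large. The positive constants $c,C$ depend only on $m,\delta$ unless we say otherwise, and $f\asymp g$ means $cg\le f\le Cg$. Put
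\[
\alpha=m+\delta,\qquad \chi=\frac{m+\delta}{2m+\delta},\qquad \kappa=\chi-\frac12,\qquad \rho=\sqrt{\frac{(m-1)(\alpha+1)}{m\alpha}}.
\]
Then $\kappa$ has the sign of $\delta$. For $\delta>0$ we have $\nu=m\chi(1+\rho)/\kappa$, and for $\delta<0$ we write $b=(1-\chi)/\chi=1/(\tau-2)>1$. Also put
\[
L=\log t,\quad N=\lfloor t/2\rfloor,\quad t_0=L^{100},\quad X^*=\log(t/t_0),\quad \eta=L^{-10}.
\]
The \emph{height} of a vertex $v$ is $x(v)=\log(t/v)$. A \emph{block} is an interval $[i\eta,(i+1)\eta)$, $i\ge0$, of heights.

\subsection{The P\'olya urn representation}

We first dispose of model (c).

\begin{lemma}[Reduction of model (c)]\label{lem:c}
The probability of any event in model {\rm(c)} is at most $t^m$ times its probability in model {\rm(d)} with $m_0=2m$.
\end{lemma}

\begin{proof}
In that version of model (d), the $i$th edge of vertex $w\ge3$ can be generated as follows. With probability $(i-1)/((2m+\delta)(w-1)+i-1)$ it copies a uniformly chosen earlier edge of $w$. Otherwise it follows the rule of model (c). Given that no edge is copied, we obtain model (c). This event has probability at least $\exp\big(-\sum_{w=3}^t\frac{m(m-1)}{2(2m+\delta)(w-1)}\big)\ge t^{-m}$.
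\end{proof}

From now on we work with models (a), (b) and (d). In model (d) we shall show that the conclusion of Theorem~\ref{thm:diam} fails with probability $o(t^{-m})$.

Each vertex $w\ge2$ has $m$ \emph{slots} $(w,i)$, one for each edge it creates. The other end of that edge is the \emph{target} of the slot. We use the following representation, due to Berger, Borgs, Chayes and Saberi \cite{BBCS}; see \cite[Theorem~5.10]{Hof} and \cite{GHHR} for these models. It is de Finetti's theorem for the urns that record whether an edge landing in $[v]$ lands on $v$.

There are independent random variables $\psi_1=1,\psi_2,\dots,\psi_t$ with the following property. Put
\[
S_v=\prod_{w=v+1}^t(1-\psi_w),\qquad \varphi_v=\psi_vS_v=S_v-S_{v-1}.
\]
Given the \emph{environment}, the targets are independent. Slot $(w,i)$ has target $v<w$ with probability $\varphi_v/T_{w,i}$, where $S_{w-1}\le T_{w,i}\le S_w$, and otherwise it forms a loop. In model (d), the environment is $(\psi_v)$, we have $T_{w,i}=S_{w-1}$, and $\psi_v$ has law ${\rm Beta}(\alpha,(2m+\delta)v+O(1))$, except that the first parameter of $\psi_2$ is $m_0+\delta$. In models (a) and (b), $1-\psi_v$ is a product of $m$ independent factors $1-\psi'$ with $\psi'\sim{\rm Beta}(\alpha/m,(2m+\delta)v+O(1))$, and the environment consists of all the $\psi'$. In model (b), $T_{w,1}=S_{w-1}$.

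Let $\gamma_v=v\psi_v/\chi$, and let $M_n$ be the $n$th moment of ${\rm Gamma}(\alpha)/\alpha$. Thus $M_0=M_1=1$ and $M_2=(\alpha+1)/\alpha$. Call $v$ \emph{old} if $v\le t^{\vep_0}$, and \emph{heavy} if $\varphi_v\ge L^3/t$.

\begin{lemma}[Good environments]\label{lem:env}
There are $\vep_0\in(0,\frac12)$ and an integer $R_0$ such that the following holds with probability $1-o(1)$ in models {\rm(a), (b)}, and with probability $1-o(t^{-m})$ in model {\rm(d)}.
\begin{itemize}
\item[\rm(i)] $\gamma_v\le L^2$ for all $v$, and $S_v=(1+O(\eta))(v/t)^\chi$ for $v\ge t_0/10$.
\item[\rm(ii)] $\sum_{v:\,x(v)\in B}\gamma_v^n/v=(1+O(\eta))M_n\eta$ for $n\in\{0,1,2,3\}$ and every block $B\subseteq[0,X^*+1]$.
\item[\rm(iii)] All old vertices are heavy in models {\rm(a), (b)}, and all but at most $R_0$ are heavy in model {\rm(d)}.
\end{itemize}
\end{lemma}

The proof is in Appendix~\ref{app:env}. \emph{Until the appendix we fix a good environment, and $\prob$ denotes the conditional law.} All estimates are uniform in this environment.

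A \emph{potential edge} $e$ is a slot together with a possible target, and $p_e$ is its probability. By (i), for $t_0\le v<w$ and $e$ from a slot of $w$ to $v$,
\begin{equation}\label{eq:edge}
p_e=(1+O(\eta))\frac{\chi\gamma_v}{\sqrt{vw}}\,e^{-\kappa|x(v)-x(w)|},\qquad \varphi_v\asymp\frac{\gamma_ve^{(1-\chi)x(v)}}{t}.
\end{equation}
Call $v$ \emph{regular} if $\frac12\le\gamma_v\le4M_2$. By (ii), the other vertices contribute at most $(\frac34+o(1))\eta$ to $\sum\gamma_v/v$ over a block. So regular vertices form a proportion at least $c$ of each block in (ii). We write $\varphi(D)=\sum_{v\in D}\varphi_v$.

\subsection{From paths to integrals}

A \emph{path} $\pi$ of length $k$ consists of distinct vertices $\pi_0,\dots,\pi_k$, with consecutive ones joined by potential edges that use distinct slots. It is present in $G$ with probability $p(\pi)=\prod_{e\in\pi}p_e$. For intervals $J=(J_1,\dots,J_{k-1})$, let $\Gamma_J(v,w)$ be the sum of $p(\pi)$ over the paths of length $k$ from $v$ to $w$ with $x(\pi_j)\in J_j$ for $0<j<k$. Its continuous analog is the kernel
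\begin{equation}\label{eq:Q}
Q_J(x_0,x_k)=\int_{J_1\times\dots\times J_{k-1}}\rho^{\#\text{turns}}\prod_{j=1}^k m\chi e^{-\kappa|x_j-x_{j-1}|}\,dx_1\cdots dx_{k-1}.
\end{equation}
Here a \emph{turn} is an index $0<j<k$ at which $x_j-x_{j-1}$ and $x_{j+1}-x_j$ have opposite signs. Moving an end point by at most $1$ changes $Q_J$ by a bounded factor.

\begin{lemma}[Path counts up to constants]\label{lem:transfer}
Let $1\le k\le L^2$, let the $J_j\subseteq[0,X^*]$ have length at least $1$, and let $v,w\ge t_0$ be distinct.
\begin{itemize}
\item[\rm(i)] We have
\[
\Gamma_J(v,w)\le C\frac{(1+\gamma_v)(1+\gamma_w)}{\sqrt{vw}}\,Q_J(x(v),x(w)).
\]
The factor $1+\gamma_v$ can be dropped if $v$ is younger than all its possible neighbors on the path, and likewise for $w$.
\item[\rm(ii)] Let $k\ge2$, $v,w>N$, $J_j\subseteq[1,X^*]$, and let $F$ be a set of at most $L^3$ vertices. The paths that use the second slots of $v$ and $w$ and have no interior vertex in $F$ contribute at least $c\,Q_J(x(v),x(w))/t$ to $\Gamma_J(v,w)$.
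\end{itemize}
\end{lemma}

\begin{proof}
The case $k=1$ is \eqref{eq:edge}. For $k\ge2$, normalize the integrand in \eqref{eq:Q} to a probability density. As a function of one coordinate, it varies by a bounded factor on unit intervals. Hence
\begin{equation}\label{eq:dens}
\text{given the other coordinates, each $x_j$ has density at most $C$.}
\end{equation}
So rounding the $J_j$ inwards or outwards to unions of blocks changes $Q_J$ by a factor $1+O(k\eta)$. We may therefore assume that they are unions of blocks.

Let $n_j$ be the number of younger neighbors of $\pi_j$ on the path. An interior vertex is a \emph{peak} if $n_j=2$, and a \emph{valley} if $n_j=0$. A valley uses two different slots. By \eqref{eq:edge} and $k\eta\to0$, the paths through a given vertex sequence have total probability of order
\[
\frac{\gamma_v^{n_0}\gamma_w^{n_k}}{\sqrt{vw}}\Big(\frac{m-1}m\Big)^{\#\text{valleys}}\prod_{j=1}^km\chi e^{-\kappa|x(\pi_j)-x(\pi_{j-1})|}\prod_{j=1}^{k-1}\frac{\gamma_{\pi_j}^{n_j}}{\pi_j}.
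\]
Fix the block $B_j$ of each $x(\pi_j)$, and call step $j$ \emph{tied} if $B_{j-1}=B_j$. If no step is tied, the blocks determine the $n_j$, and the sum over $\pi_j$ gives $(1+O(\eta))M_{n_j}\eta$. Requiring distinct vertices outside $F$ removes only $O((k+|F|)L^4/t_0)=o(\eta^2)$ from each sum. Peaks and valleys alternate, and $\rho^2=M_2(m-1)/m$. So, apart from the first factor, the sum has the order of the integral \eqref{eq:Q} over $B_1\times\dots\times B_{k-1}$. If $n$ steps are tied, use $\gamma^{n_j}\le1+\gamma^2$ at the at most $2n$ vertices involved. This gives the same upper bound with an extra factor $C^{n}$.

By \eqref{eq:dens}, applied from right to left, $n$ given steps among the first $k-1$ are all tied with probability at most $(C\eta)^n$. Thus $C^{\#\text{ties}}$ has bounded mean, which proves (i). With probability $1-O(k\eta)$ there is no tie. This proves (ii), since prescribing two slots costs a factor $m^{-2}$.
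\end{proof}

The next three lemmas estimate the kernel. They are proved in Appendices~\ref{app:walk}--\ref{app:bar}.

\begin{lemma}[The kernel for $\delta>0$]\label{lem:pos}
Let $\delta>0$, and write $Q_k^+$ for \eqref{eq:Q} with all $J_j=[0,\infty)$. For $x,y\ge0$ and $0\le\theta\le\kappa/2$,
\begin{gather}
Q_k^+(x,y)\le C\nu^k(1+x)(1+y)k^{-3/2},\label{eq:ballot}\\
\int_0^\infty Q_k^+(x,y)e^{\theta y}\,dy\le C\nu^ke^{\theta x+C\theta^2k}.\label{eq:mgf}
\end{gather}
Moreover, there is $K\ge1$ such that $Q_J(0,0)\ge c\nu^kk^{-3/2}$ for all large $k$ when $J_j=[0,K+(j\wedge(k-j))\log\nu]$.
\end{lemma}

\begin{lemma}[The kernel for $\delta=0$]\label{lem:crit}
Let $\delta=0$. There is $\vep_1>0$ with the following property. If $J_j=[z,z+X_j]$ and $\sum_j\big(\log(X_{j+1}/X_j)\big)^2\le\vep_1$, then $Q_J(x,y)\asymp\prod_{j=1}^{k-1}aX_j$ for all $x,y$.
\end{lemma}

\begin{lemma}[The barriers for $\delta=0$]\label{lem:bar}
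Let $\delta=0$, and let $g(y)=y/2\pm\log\log y$, with either sign. For large $K$, the recursion
\[
Y_0=K,\qquad g(Y_j)-g(Y_{j-1})=\log(aY_j)
\]
defines an increasing sequence with
\[
Z_j:=\prod_{i=1}^jaY_i=e^{g(Y_j)-g(K)},\qquad \sum_{j\ge1}\frac1{Y_j\log Y_j}\le1,\qquad \sum_{j\ge0}\Big(\log\frac{Y_{j+1}}{Y_j}\Big)^2\le\frac{\vep_1}2.
\]
If $h$ is the last index with $Y_h\le X^*-1$, then $Y_h=L-O(\log L)$ and $2h=\ell_t+O_K(1)$.
\end{lemma}

\section{The lower bounds in Theorems \ref{thm:diam} and \ref{thm:typ}}\label{sec:lower}

We first show that most pairs of late vertices are far apart. We then find two pendant trees that are attached only to such pairs.

\subsection{Distances between late vertices}

Fix $\zeta\in(0,\frac14]$. In this subsection, constants may depend on $\zeta$. Let $V=\{v:\zeta t<v\le t\}$, and let $\omega$ be the probability measure on $V$ with $\omega_v$ proportional to $1+\gamma_v$. By Lemma~\ref{lem:env}(ii), $\omega_v\asymp(1+\gamma_v)/t$ and
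\begin{equation}\label{eq:omega}
\sum_{v\in V}\omega_v(1+\gamma_v)v^{-1/2}\le Ct^{-1/2}.
\end{equation}

\begin{proposition}[Most late vertices are far apart]\label{prop:far}
Let $\vep>0$. For $\delta>0$, let $h$ be any integer in $[\ell_t/4,\ell_t/2]$ and put $q=\nu^{2h-\ell_t}\vee L^{-1}$. For $\delta\le0$, put $q=L^{-1}$ and let $h$ be a suitable integer with $2h=\ell_t+O_{\zeta,\vep}(1)$. With probability $1-o(t^{-m})$ there is a set $A\subseteq V$ such that $\omega(V\setminus A)\le\vep$ and
\begin{align*}
\omega^{\otimes2}\{(v,w)\in A\times A:\dist_G(v,w)\le2h\}&\le Cq,\\
\omega^{\otimes2}\{(v,w)\in A\times V:\dist_G(v,w)\le h\}&\le t^{-1/5}.
\end{align*}
\end{proposition}

The proof uses a \emph{barrier} $\log(1/\zeta)=X_0\le X_1\le\dots\le X_h\le X^*$. Write $Q_{i,j}$ for the kernel with intervals $[0,X_l]$, $i<l<j$, and $\bar Q_{i,j}$ for its supremum over end points in $[0,X_i]\times[0,X_j]$. Write $\widehat Q_k$ for the supremum, over end points in $[0,X_0]$, of the kernel with intervals $[0,X_{l\wedge(k-l)}]$, $0<l<k$.

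\begin{lemma}[Choice of the barrier]\label{lem:choice}
For every $\vep'>0$, the barrier, and for $\delta\le0$ the integer $h=\ell_t/2+O_{\zeta,\vep'}(1)$, can be chosen such that
\begin{gather}
e^{-\chi X_1}+\sum_{j=1}^{h-1}e^{-\chi X_{j+1}}\sup_{0\le x\le X_0}\int_0^{X_j}Q_{0,j}(x,y)e^{\kappa y}\,dy\le\vep',\label{eq:B1}\\
\bar Q_{i,j}\le L^4\sqrt t\ \text{ for all }i<j\le h,\qquad \bar Q_{i,j}\le t^{1/4+o(1)}\ \text{ if }j-i\le h/2,\label{eq:B2}\\
\sum_{k=1}^{2h}\widehat Q_k\le Ctq.\label{eq:B3}
\end{gather}
\end{lemma}

\begin{proof}
\emph{The case $\delta>0$.} Take $X_j=X^*$ for $j\ge1$. Since $\nu^{\ell_t}=tL^{3/2}$, both \eqref{eq:B2} and \eqref{eq:B3} follow from \eqref{eq:ballot}. For $y\le X^*$ and $\theta\le\kappa/2$ we have $e^{\kappa y-\chi X^*}\le e^{-X^*/2+\theta(y-X^*)}$. By \eqref{eq:mgf}, the left side of \eqref{eq:B1} is at most $t^{-\theta+C\theta^2+o(1)}$. This tends to zero if $\theta$ is small.

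\emph{The case $\delta=0$.} Use Lemma~\ref{lem:bar} with the minus sign, and take its $h$ and $X_j=Y_j$ for $j\ge1$. By Lemma~\ref{lem:crit}, the $j$th term of the sum in \eqref{eq:B1} is at most
\[
Ce^{-Y_{j+1}/2}Z_j\le \frac{Ce^{-g(K)}}{Y_{j+1}\log Y_{j+1}}.
\]
So \eqref{eq:B1} holds for large $K$. Also $Z_h\le\sqrt{t/t_0}$, $\bar Q_{i,j}\le CZ_h$ and $\widehat Q_k\le CZ_h^2$. Finally, $h\sim L/(2\log L)$ gives $(aL)^{h/2}=t^{1/4+o(1)}$. This proves \eqref{eq:B2} and \eqref{eq:B3}.

\emph{The case $\delta<0$.} For large $K$ and $j\ge0$, define
\[
\chi X_{j+1}=(1-2\chi)(X_{j-1}+X_{j-3}+\cdots)+K(j+1)^3,
\]
where the sum runs over positive indices. The sequence is increasing. Subtracting the equation for $X_{j-1}$ gives $X_{j+1}\le bX_{j-1}+CKj^2$, so $X_j\le CKb^{j/2}$.

Consider heights $x_0,\dots,x_j$ below the barrier, and let $D$ be their total descent. Their interior local maxima are not adjacent, so $D\le X_0+X_{j-1}+X_{j-3}+\cdots$. Moreover,
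\[
|\kappa|\Big(\sum_{i=1}^j|x_i-x_{i-1}|-x_j\Big)\le2|\kappa|D=(1-2\chi)D.
\]
Hence the $j$th term in \eqref{eq:B1} is at most $C^j\big(\prod_{i=1}^jX_i\big)e^{-K(j+1)^3}\le e^{-K(j+1)/2}$, and \eqref{eq:B1} holds for large $K$. All kernels in \eqref{eq:B2} and \eqref{eq:B3} are at most $\exp(C\sum_{i\le h}X_i)$. This is at most $t^{1/5}$ when $h=\lfloor2\log_b(cL/K)\rfloor$ with $c$ small.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:far}]
We use three kinds of paths as \emph{witnesses}:
\begin{enumerate}
\item paths of length $j+1\le h$ from $V$, with $x(\pi_l)\le X_l$ for $l\le j$ and $x(\pi_{j+1})>X_{j+1}$;
\item paths of length $0\le k\le2h$ with both ends in $V$ and $x(\pi_l)\le X_{l\wedge(k-l)}$ for all $l$;
\item paths of length $0\le k\le h$ with both ends in $V$ and $x(\pi_l)\le X_l$ for all $l$.
\end{enumerate}
Let $A$ consist of the vertices of $V$ at which no witness of the first kind in $G$ starts. Put $\Theta_1=\omega(V\setminus A)$. For $i=2,3$, let $\Theta_i$ be the $\omega^{\otimes2}$-measure of the pairs joined in $G$ by a witness of kind $i$. A path in $G$ that starts in $A$ stays below the barrier for $h$ steps. So it suffices to bound $\Theta_1,\Theta_2,\Theta_3$.

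Let $W_i$ be the sum of $p(\pi)$ over the witnesses of kind $i$, weighted by $\omega_{\pi_0}$ if $i=1$ and by $\omega_{\pi_0}\omega_{\pi_k}$ otherwise. The last edge of a witness of the first kind uses a slot of $u=\pi_j$. By Lemma~\ref{lem:env}(i), the possible last edges have total probability at most $Ce^{-\chi(X_{j+1}-x(u))}$. Apply Lemma~\ref{lem:transfer}(i) and \eqref{eq:omega}, write $(tu)^{-1/2}=u^{-1}e^{-x(u)/2}$, and sum over $u$ by Lemma~\ref{lem:env}(ii). This shows that $W_1$ is at most $C$ times the left side of \eqref{eq:B1}. The other two sums are bounded directly by Lemma~\ref{lem:transfer}(i), \eqref{eq:omega}, \eqref{eq:B2} and \eqref{eq:B3}. We obtain
\[
W_1\le C\vep',\qquad W_2\le Cq,\qquad W_3\le t^{-1/2+o(1)}.
\]

To get a small failure probability we bound a high moment. Let $n=\lfloor L^2\rfloor$, and sample $n$ independent starting points from $\omega$, or $n$ pairs if $i=2,3$. Then $\expec[\Theta_i^n]$ is the probability that every sample has a witness in $G$. On this event, choose witnesses and \emph{record} a part of each, in order. Let $U$ be the set of vertices on the earlier records, so $|U|\le CL^3$. If the current witness avoids $U$, record all of it; for $i=1$ its last vertex is ignored in this test. Otherwise record the piece that runs from a sampled end to the first vertex in $U$. For $i=2,3$, choose the end so that this piece has at most half the length of the witness.

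Each recorded edge has an end outside the current set $U$. So the records are edge-disjoint, and they are all present with probability at most the product of their probabilities. Summing over the records from last to first gives
\[
\expec[\Theta_i^n]\le(W_i+W_i')^n,
\]
where $W_i'$ bounds the weighted sum over the possible pieces ending in a given set $U$. Such a piece ends at a vertex $u\ge t_0$. For $i=1,2$ it has length at most $h$ and stays below the barrier. So Lemma~\ref{lem:transfer}(i), \eqref{eq:omega} and \eqref{eq:B2} give
\[
W_i'\le C|U|\Big(\max_v\omega_v+h\,\frac{L^2\cdot L^4\sqrt t}{\sqrt{tt_0}}\Big)\le CL^{-40}.
\]
For $i=3$, the piece occupies one of at most $h^2$ time intervals of length at most $h/2$. The second bound in \eqref{eq:B2} then gives $W_3'\le t^{-1/4+o(1)}$. By Markov's inequality, $\Theta_i\le2(W_i+W_i')$ except with probability $2^{-n}=o(t^{-m})$. Taking $\vep'$ small completes the proof.
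\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:typ}]
We have $1/t\le C\omega_v$ on $V$. Hence
\[
\prob(\dist_G(o_1,o_2)\le2h)\le2\zeta+C\vep+Cq+o(1).
\]
Choose $\zeta$ small, and then $\vep$ small. For $\delta>0$, also let $\ell_t-2h$ be large and bounded.
\end{proof}

\subsection{Pendant trees}

Let $V'=(t/4,N]$, and let $\mu_v=\varphi_v/\varphi(V')$ for $v\in V'$. Apply Proposition~\ref{prop:far} with $\zeta=\frac14$ and small $\vep$, taking $h=\lfloor(\ell_t-\log_\nu L)/2\rfloor$ if $\delta>0$. In all cases $q=1/L$ and
\begin{equation}\label{eq:h}
2h=d_t-2\log_mL+O(1).
\end{equation}
Call a graph $H$ that contains $V'$ \emph{spread} if some $A\subseteq V'$ satisfies $\mu(A)\ge\frac34$ and
\begin{align}
\mu^{\otimes2}\{(v,w)\in A\times A:\dist_H(v,w)\le2h\}&\le C_1/L,\label{eq:sp1}\\
\mu^{\otimes2}\{(v,w)\in A\times V':\dist_H(v,w)\le h\}&\le C_1t^{-1/5}.\label{eq:sp2}
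\end{align}
Since $\mu\le C\omega$, we can fix $C_1$ such that $G$ is spread with probability $1-o(t^{-m})$. When it is, so is every subgraph that contains $V'$.

Let $\vep_2>0$ be a small constant, and let $r$ be the largest integer with $s:=m^{r+1}\le\vep_2L$. A \emph{pendant tree} is a component of the graph induced on $(N,t]$ with three properties. It is a complete $m$-ary tree of depth $r$. The slots of its non-leaves point to their children. The $s$ slots of its leaves point into $V'$.

\begin{lemma}[There are many pendant trees]\label{lem:trees}
If $\vep_2$ is small, then with probability $1-o(t^{-m})$ there are at least $t^{4/5}$ pendant trees.
\end{lemma}

\begin{proof}
Split $(N,t]$ into intervals $I_0,\dots,I_r$, from young to old, with $|I_i|\ge ct/(r-i+1)^2$. The tree has $n\le s$ nodes. Label those at depth $i$ by distinct regular vertices of $I_i$. Since $\sum_im^i\log(r-i+1)\le Cs$, there are at least $t^ne^{-Cs}$ labelings.

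Fix a labeling, with the $i$th slot of each non-leaf assigned to its $i$th child. Each of the $n-1$ tree edges has probability at least $c/t$. Each leaf slot points into $V'$ with probability at least $c$. Every other slot hits the tree with probability at most $Cs/t$. So the expected number of pendant trees is at least $te^{-Cs}\ge t^{9/10}$. Changing one target changes their number by at most $3$. The bounded differences inequality, applied to the at most $mt$ independent targets, proves the claim.
\end{proof}

\begin{proposition}[Two distant roots]\label{prop:roots}
With probability $1-o(t^{-m})$, two vertices of $G$ are at distance more than $2h+2r$.
\end{proposition}

\begin{proof}
For each slot of $(N,t]$, expose whether its target lies in $V'$, and expose the target if it does not. This determines the pendant trees. Select the first $2n_1$ of them, where $n_1=\lceil t^{1/20}\rceil$. Expose all other targets except those of the leaf slots of the selected trees. These $2n_1s$ targets are then independent with law $\mu$. The graph $H$ obtained by deleting the selected trees is now known. We may assume that $H$ is spread, and we fix a corresponding set $A$.

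Let $R=10m+10$. For $\cZ\subseteq V'$ with $|\cZ|\le2R$, put $A_\cZ=\{v\in A:\dist_H(v,\cZ)>h\}$. The vertices of $A$ within distance $h$ of a given vertex are within distance $2h$ of each other. By \eqref{eq:sp1}, they have measure at most $\sqrt{C_1/L}$. Hence $\mu(A_\cZ)\ge\frac12$.

Call two selected trees \emph{$\cZ$-separated} if all their targets lie in $A_\cZ$, and each target of one is at $H$-distance more than $2h$ from each target of the other. Under $\mu(\cdot\mid A_\cZ)^{\otimes2}$, a pair is within distance $2h$ with probability at most $4C_1/L$. By Jensen's inequality, applied once for each tree, two given trees are $\cZ$-separated with probability
\[
q'\ge4^{-s}(1-4C_1/L)^{s^2}\ge t^{-1/40},
\]
if $\vep_2$ is small. With probability at least $q'/2$, the targets of one tree are such that a second tree is $\cZ$-separated from it with probability at least $q'/2$. Splitting the trees into two groups of size $n_1$, we see that no pair is $\cZ$-separated with probability at most $2(1-q'/2)^{n_1}$. There are at most $t^{2R}$ sets $\cZ$. So, with probability $1-o(t^{-m})$, a $\cZ$-separated pair exists for every $\cZ$.

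Next we exclude shortcuts through other trees. Call two leaf slots \emph{linked} if their targets are within $H$-distance $h$ and at least one of the targets lies in $A$. By \eqref{eq:sp2}, there are $R$ disjoint linked pairs with probability at most $(C(n_1s)^2t^{-1/5})^R=o(t^{-m})$. Otherwise, let $\cZ$ be the set of targets of a maximal family of disjoint linked pairs. Every linked pair has a target in $\cZ$, so no slot with target in $A_\cZ$ is linked to another slot.

Take a $\cZ$-separated pair of trees, and a path between their roots. The path contains a segment from a target of the first tree to a target of the second that avoids both trees. If the segment stays in $H$, its length exceeds $2h$. If it enters another selected tree, then its first and last parts in $H$ each have length more than $h$. The rest of the path has length at least $2(r+1)$.
\end{proof}

By \eqref{eq:h}, $2h+2r=d_t+O(1)$. Together with the connectivity proved below, this gives the lower bound in Theorem~\ref{thm:diam}.

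\section{The upper bounds in Theorems \ref{thm:diam} and \ref{thm:typ}}\label{sec:upper}

The proof has two steps. We first join two sets of $s$ late vertices, with failure probability exponentially small in $s$. We then reach such a set from any vertex in about $\log_ms$ steps. Put $k(s)=\ell_t-\log_\nu s$ if $\delta>0$, and $k(s)=\ell_t$ if $\delta\le0$.

\begin{proposition}[Connecting two sets]\label{prop:connect}
Let $1\le s\le L^2$. Let $\cA,\cB\subseteq(N,t]$ be disjoint sets of size $s$, and let $F$ be a set of at most $L^3$ vertices. With probability at least $1-Ce^{-cs}$, there is a path from $\cA$ to $\cB$ of length at most $k(s)+C$ that uses only second slots of $\cA\cup\cB$ and slots of $[N]\setminus F$.
\end{proposition}

\subsection{Connecting two sets for $\delta\ge0$}

We count paths of a fixed length $k=k(s)+O(1)$ with heights in $J_j=[1,1+X_j]$, where $X_j=X_{k-j}$.
\begin{itemize}
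\item For $\delta>0$, let $k=\lceil k(s)\rceil$ and $X_j=K+(j\wedge(k-j))\log\nu$, with $K$ from Lemma~\ref{lem:pos}. Put $\lambda_j=\nu$ and $\beta=\frac32$.
\item For $\delta=0$, use Lemma~\ref{lem:bar} with the plus sign and a fixed large $K$. Let $k=2h+K'$ for a large integer constant $K'$, and let $X_j=Y_{j\wedge(k-j)\wedge h}$. Put $\lambda_j=aX_j$ and $\beta=0$.
\end{itemize}
In both cases $J_j\subseteq[1,X^*]$ and $2\le\lambda_j\le CL$. Write $\Lambda_{i,j}=\prod_{i<l<j}\lambda_l$ and $\Lambda=\Lambda_{0,k}$. Let $\Gamma_{i,j}$ be the path sum with intervals $J_l$, $i<l<j$. Lemmas~\ref{lem:transfer}--\ref{lem:crit} give
\begin{equation}\label{eq:seg}
\Gamma_{i,j}(v,w)\le C\,\frac{(1+\gamma_v)(1+\gamma_w)}{\sqrt{vw}}\,\Lambda_{i,j}\Big(\frac{(1+x(v))(1+x(w))}{j-i}\Big)^\beta,
\end{equation}
where the factor $1+\gamma$ is absent at an end in $\cA\cup\cB$. We also have
\begin{equation}\label{eq:Xi}
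\frac{\Lambda}{tk^\beta}\ge\frac cs,\qquad \Xi:=\sum_{i=1}^{k-1}\frac{i^\beta(2+X_i)^{3\beta}e^{X_i/2}}{\lambda_i\Lambda_{0,i+1}}\le C.
\end{equation}
For $\delta>0$ this is immediate, as $e^{X_i/2}\le C\nu^{i/2}$. For $\delta=0$, we have $Z_h\ge\sqrt t\,L^{-C}$, so $\Lambda=Z_h^2(aY_h)^{K'-1}\ge t$ for large $K'$. The terms of $\Xi$ are then at most $C/(Y_i\log Y_i)$ for $i\le h$, and at most $C2^{h-i}$ for $i>h$.

\begin{proof}[Proof of Proposition~\ref{prop:connect} for $\delta\ge0$]
Call a path of length $k$ from $\cA$ to $\cB$ \emph{admissible} if it uses the second slots of its ends, and its interior vertices avoid $F$ and satisfy $x(\pi_j)\in J_j$. Let $\Sigma$ be the sum of $p(\pi)$ over admissible paths, and put $\Sigma_0=s^2\Lambda/(tk^\beta)$. By Lemma~\ref{lem:transfer}(ii), Lemmas~\ref{lem:pos} and~\ref{lem:crit}, translation invariance of the kernel, and \eqref{eq:seg},
\[
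\Sigma\asymp\Sigma_0\ge cs.
\]

We first pass to the model in which every potential edge $e$ is present independently with probability $p_e$. This is McDiarmid's comparison argument \cite{McD}. Replace the slots one at a time. A path uses each slot at most once. So, given all other slots, either an admissible path is already present, or one is present exactly when the current slot supplies an edge from a certain set $E$. As $\sum_{e\in E}p_e\ge1-\prod_{e\in E}(1-p_e)$, the replacement cannot increase the probability that an admissible path exists.

In the independent model, Janson's inequality \cite[Theorem~2.18]{JLR} bounds the probability of having no admissible path by $\exp(-\Sigma^2/\bar\Delta)$. Here $\bar\Delta$ is the sum of $\prod_{e\in\pi\cup\pi'}p_e$ over ordered pairs of admissible paths with a common edge, including $\pi=\pi'$. So it suffices to prove that
\begin{equation}\label{eq:Delta}
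\bar\Delta\le\Sigma+C\Sigma_0^2/s.
\end{equation}
The diagonal contributes $\Sigma$. For $\pi'\ne\pi$, split the edges of $\pi'$ that are not in $\pi$ into maximal \emph{runs} of consecutive edges.

\emph{One run.} Suppose that the run occupies the times $[i,j]$ of $\pi'$. The only vertices of $\pi$ in $\cA\cup\cB$ are its ends. So $\pi$ and $\pi'$ have the same first $i$ edges and the same last $k-j$ edges. If $0<i<j<k$, the contribution is at most
\[
\sum_{w\in\cA,\,w'\in\cB}\ \sum_{x(v)\in J_i,\,x(v')\in J_j}\Gamma_{0,i}(w,v)\,\Gamma_{i,j}(v,v')^2\,\Gamma_{j,k}(v',w').
\]
Insert \eqref{eq:seg}. By Lemma~\ref{lem:env}(ii),
\[
\sum_{x(v)\in J_i}\frac{(1+\gamma_v)^3(1+x(v))^{3\beta}}{v^{3/2}}\le\frac{C(2+X_i)^{3\beta}e^{X_i/2}}{\sqrt t}.
\]
Further, by the symmetry of the $\lambda_l$,
\[
\Lambda_{0,i}\Lambda_{i,j}^2\Lambda_{j,k}=\frac{\Lambda^2}{\lambda_i\Lambda_{0,i+1}\,\lambda_{k-j}\Lambda_{0,k-j+1}},\qquad \frac1{i(j-i)^2(k-j)}\le\frac{9i(k-j)}{k^2}.
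\]
The sum over $i,j$ is therefore at most $Cs^2(\Lambda/(tk^\beta))^2\Xi^2\le C\Sigma_0^2/s^2$. If $0<i<j=k$, there is one branch point and there are three ends in $\cA\cup\cB$. The same computation gives $Cs^3(\Lambda/(tk^\beta))^2\Xi\le C\Sigma_0^2/s$. The case $0=i<j<k$ is symmetric.

\emph{At least two runs.} Fix $\pi$, and suppose that there are $n\ge2$ runs. The times and the end vertices of the runs can be chosen in at most $s^2(k+1)^{4n}$ ways, and they determine the shared parts of $\pi'$. By \eqref{eq:seg}, a run from $v$ at time $i$ to $v'$ at time $j$ contributes at most $CL^7\Lambda_{i,j}/\sqrt{vv'}$. If the first run starts at $v$ at time $i$, then \eqref{eq:Xi} gives $v^{-1/2}\le CLt^{-1/2}\Lambda_{0,i+1}$, with $\Lambda_{0,1}=1$. The symmetric bound holds at the end of the last run. The other $2n-2$ end vertices are at least $t_0$. The products $\Lambda_{\cdot,\cdot}$ that occur have disjoint index sets, so together they are at most $\Lambda$. Hence the sum over $\pi'$ is at most
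\[
Cs^2L^2\frac\Lambda t\sum_{n\ge2}(CL^{11})^nt_0^{1-n}\le\Sigma_0L^{-70}.
\]
Summing over $\pi$ gives at most $C\Sigma_0^2L^{-70}\le C\Sigma_0^2/s$. This proves \eqref{eq:Delta}.
\end{proof}

\subsection{Connecting two sets for $\delta<0$}

Here we climb through layers of older and older vertices by means of connectors, as in \cite{DHH}. We keep of order $s$ vertices in each layer.

\begin{proof}[Proof of Proposition~\ref{prop:connect} for $\delta<0$]
Fix $\vartheta$ with $1/(2(1-\chi))<\vartheta<1$. Choose a large constant $K$ and then a large constant $y_0$, and define
\[
y_{j+1}=\big(by_j-K(j+1)/\chi\big)\wedge\vartheta L.
\]
For large $y_0$ we have $y_j\ge2b^j\wedge\vartheta L$. So $y_n=\vartheta L$ for some $n\le\log_bL+1$. Let $W_j$ be the set of regular vertices with height in $[y_j,y_j+1]$. Each has $\varphi_v\ge ce^{(1-\chi)y_j}/t$. Also $\varphi(W_j)\ge ce^{-\chi y_j}$, even after deleting $L^2$ vertices.

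Expose the second slots of $\cA$ one at a time. Each hits a new vertex of $W_0$ with conditional probability bounded below. So, except with probability $Ce^{-cs}$, they hit a set $D_0\subseteq W_0$ of size $s'=\lceil c's\rceil$, for a constant $c'>0$.

Reserve disjoint sets of \emph{connectors} in $(t/4,N]\setminus F$: two sets of size at least $c2^{-j}t$ for each $j<n$, one for $\cA$ and one for $\cB$, and a last set of size at least $ct$. Suppose that $D_j\subseteq W_j$ of size $s'$ has been found. Examine the connectors for step $j$ one at a time, until $s'$ of them have succeeded. A connector succeeds if its first slot hits $D_j$ and its second slot hits a new vertex of $W_{j+1}$. This has conditional probability at least
\[
cs'e^{(1-\chi)y_j-\chi y_{j+1}}/t\ge cs'e^{K(j+1)}/t.
\]
For large $K$, the binomial variable with this success probability and one trial per connector has mean at least $8(j+1)s'$. By Chernoff's bound, we find $D_{j+1}\subseteq W_{j+1}$ of size $s'$ except with probability $e^{-(j+1)s'}$.

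Do the same from $\cB$. With probability at least $1-Ce^{-cs}$, both $\cA$ and $\cB$ are within distance $2n+1$ of a vertex of $W_n$. Each connector in the last set joins these two vertices with probability at least $ct^{2(1-\chi)\vartheta-2}$. So one of them does, except with probability $\exp(-t^c)$. The total length is at most $4n+4\le\ell_t+C$.
\end{proof}

\subsection{Connecting every vertex}

Let $\cK$ be the event that every vertex that is not old has a slot that is not a loop. It is certain in models (b) and (d). In model (a), $\prob(\cK^c)\le\sum_{v>t^{\vep_0}}(CL^2/v)^2=o(1)$.

\begin{lemma}[Neighborhoods grow at rate at least $m$]\label{lem:explore}
Let $1\le s\le L^2$ and $u\in[t]$. One can expose, one at a time, slots of at most $L^3/2$ vertices so that the following holds with probability at least $1-Ce^{-cs}-t^{-m-4}$. Either we see that $\cK$ fails, or we find a set $D\subseteq[N]$ with $\varphi(D)\ge cs/t$ whose vertices are within distance $\log_ms+C$ of $u$.
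\end{lemma}

\begin{proof}
Explore from $u$ in breadth-first order, following slots to their targets. Stop on finding an old vertex, or when a generation is empty or has at least $s$ vertices, or at generation $\lceil\log_ms\rceil+R$. Here $R$ is a large constant. At most $Cs\log L$ vertices are involved.

Suppose that we find an old vertex. If it is heavy, let $D$ consist of this vertex. Otherwise we are in model (d), and we follow first slots from it. By Lemma~\ref{lem:env}(iii), within $R_0$ steps we reach a heavy old vertex or vertex $1$. In model (d), vertex $1$ is always within distance $R_0$ of all of $[R_0+1]$, and this set contains a heavy vertex. In each case one heavy old vertex serves as $D$.

Suppose now that no old vertex is found. A \emph{collision} is a slot whose target was already discovered. A given discovered vertex is hit with probability at most $CL^2t^{-\vep_0}$. So there are $R$ or more collisions with probability at most $(CL^8t^{-\vep_0})^R\le t^{-m-4}$. If a generation is empty, then the oldest discovered vertex has only loops, and $\cK$ fails. Otherwise, if generation $i$ has size $n_i$ and causes $c_i$ collisions, then
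\[
n_{i+1}\ge\max(1,mn_i-c_i)\ge m^{1-c_i}n_i.
\]
With fewer than $R$ collisions we therefore stop at a generation of size at least $s$.

Expose the first slots of $s$ vertices $w$ of this generation. With conditional probability at least $c$, each hits a regular vertex that has height in $[x(w)+1,x(w)+2]$ and was not hit earlier in this last step. Such vertices lie in $[N]$ and have $\varphi_v\ge c/t$. Except with probability $Ce^{-cs}$ we obtain at least $cs$ of them, and they form $D$.
\end{proof}

\begin{proposition}[The tail of a distance]\label{prop:tail}
For $1\le s\le L^2$ and all $u,v\in[t]$,
\[
\prob\big(\cK\cap\{\dist_G(u,v)>k(s)+2\log_ms+C\}\big)\le Ce^{-cs}+2t^{-m-4}.
\]
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:explore} to $u$ and to $v$, obtaining $D_u$ and $D_v$. Let $F$ be the set of vertices with an exposed slot, so $|F|\le L^3$. Given the two explorations, the slots of all other vertices are independent and have their original laws.

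Expose the first slots of $(N,t]\setminus F$. Those in $(N,3t/4]$ hit $D_u$, and those in $(3t/4,t]$ hit $D_v$, independently and with probability at least $cs/t$ each. Except with probability $Ce^{-cs}$, we obtain disjoint sets $\cA$ and $\cB$ of $\lceil c's\rceil$ neighbors of $D_u$ and of $D_v$. The slots used in Proposition~\ref{prop:connect} are still unexposed, and $k(\lceil c's\rceil)=k(s)+O(1)$. That proposition completes the proof.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:diam} and~\ref{thm:typ}]
Taking $s$ to be a large constant in Proposition~\ref{prop:tail} gives the upper bound in Theorem~\ref{thm:typ}. Next take $s=\lceil KL\rceil$ with $K$ a large constant. Then $k(s)+2\log_ms=d_t+O(1)$. By a union bound over pairs, the probability that $\cK$ holds and some distance exceeds $d_t+C$ is $o(t^{-m})$. The lower bounds were proved in Section~\ref{sec:lower}.

Averaging over the environment by Lemma~\ref{lem:env} proves both theorems for models (a), (b) and (d). In model (d), the conclusion of Theorem~\ref{thm:diam} fails with probability $o(t^{-m})$. So Lemma~\ref{lem:c} gives that theorem for model (c).
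\end{proof}

\appendix
\section{Appendix}

\subsection{The environment: Proof of Lemma \ref{lem:env}}\label{app:env}

In models (a) and (b), $\psi_v$ lies between the largest of its $m$ variables $\psi'$ and their sum, and it differs from the sum by at most the square of the sum. So in all models the Beta laws give, uniformly in $v$,
\[
\prob(\gamma_v>y)\le Ce^{-cy},\qquad \expec[\gamma_v^n]=M_n+O(1/v)\ \ (n\le3),\qquad \prob(\psi_v<y)\le C(vy)^{\alpha/m}.
\]
Thus $\max_v\gamma_v\le L^2$ except with probability $Cte^{-cL^2}$. In the sums below we may replace $\gamma_v$ by $\gamma_v\wedge L^2$, which changes the moments by $o(1/t)$.

Each block in (ii) contains at least $cL^{90}$ vertices. By Hoeffding's inequality, the estimate for it fails with probability at most $2\exp(-c\eta^2L^{90}/L^{12})$. For $v\ge t_0/10$ we have
\[
-\log S_v=\chi\sum_{w=v+1}^t\gamma_w/w+O(L^4/v).
\]
The sum differs from its mean $\log(t/v)+O(1/v)$ by more than $\eta$ with probability at most $2\exp(-c\eta^2v/L^4)$. Union bounds prove (i) and (ii).

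For (iii), put $\vep=(1-\chi)/3$. A vertex is heavy if $\psi_v\ge t^{-\vep}$ and $S_v\ge t^{-\chi-\vep}$. For small $\vep_0$, the expected number of old vertices with $\psi_v<t^{-\vep}$ is at most $t^{-c}$. By independence, there are $R$ or more of them with probability at most $t^{-cR}$. In models (a) and (b), $\log S_1$ has mean $-\chi L+O(1)$ and bounded variance. So \whp\ $S_v\ge S_1\ge t^{-\chi-\vep}$ for all $v$, and (iii) follows.

In model (d), fix an integer $n>(m+1)/\vep$. For $w$ larger than a constant $v_0$, we have $\expec[(1-\psi_w)^{-n}]=1+n\chi/w+O(w^{-2})$. Hence $\expec[S_{v_0}^{-n}]\le Ct^{n\chi}$, and $\prob(S_{v_0}<t^{-\chi-\vep})=o(t^{-m})$. Take $R_0=v_0+R$ with $R$ large. \qed

\subsection{A persistent random walk: Proof of Lemma \ref{lem:pos}}\label{app:walk}

Let $(\sigma_j)_{j\ge0}$ be the stationary Markov chain on $\{\pm1\}$ that changes sign with probability $\rho/(1+\rho)$. Let $E_j$ be independent exponential variables of rate $\kappa$, and put $W_j=x+\sum_{i=1}^j\sigma_iE_i$. Since $\nu=m\chi(1+\rho)/\kappa$, the integrand in \eqref{eq:Q} is $2\nu^k/(1+\rho)$ times the density of $(W_1,\dots,W_k)$.

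We have $\expec[\sigma_{j+1}\mid\sigma_j]=\frac{1-\rho}{1+\rho}\sigma_j$. Therefore $\widetilde W_j=W_j+\frac{1-\rho}{2\rho\kappa}\sigma_j$ is a martingale. Its increments have conditional variance at least $\kappa^{-2}$, and are bounded in absolute value by $E_j+C$. The latter gives \eqref{eq:mgf}. Given the signs, at least $k/2$ of the first $k$ steps have the same sign, and their sum has density at most $C/\sqrt k$. So
\begin{equation}\label{eq:sup}
Q_k^+(x,y)\le C\nu^kk^{-1/2}.
\end{equation}

We next show that
\begin{equation}\label{eq:surv}
\int_0^\infty Q_k^+(x,y)\,dy\le C\nu^k(1+x)k^{-1/2}.
\end{equation}
We may assume that $1+x\le R:=\sqrt k$. Let $T$ be the exit time of $W$ from $[0,R]$. It has finite mean, and the overshoot on either side is exponential. Optional stopping gives $\prob(W_T>R)\le C(1+x)/R$, and then
\[
\kappa^{-2}\expec[T]\le\expec[(\widetilde W_T-\widetilde W_0)^2]\le C(1+x)R.
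\]
The walk stays nonnegative for $k$ steps with probability at most $\prob(W_T>R)+\expec[T]/k$. This proves \eqref{eq:surv}.

Cutting the integral \eqref{eq:Q} at an index loses only the factor for a possible turn there, and $Q_k^+$ is symmetric. For $k\ge3$, cut it into three nearly equal parts, as is usual for ballot estimates. Use \eqref{eq:sup} for the middle part and \eqref{eq:surv} for the other two. This proves \eqref{eq:ballot}, which for $k\le2$ follows from \eqref{eq:sup}.

For the lower bound we use the cycle lemma. Consider $k$ increments with sum zero, and count turns cyclically, which changes the integrand by a bounded factor. The resulting weight is invariant under cyclic shifts. For almost every sequence, exactly one of the $k$ shifts has nonnegative partial sums. Hence $Q_k^+(0,0)\ge c\nu^kf_k/k$, where $f_k$ is the density of $W_k-x$ at $0$. Given that $n$ of the signs are positive, with $0<n<k$, this density equals
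\[
\int_0^\infty\frac{\kappa^ky^{k-2}e^{-2\kappa y}}{(n-1)!\,(k-n-1)!}\,dy=\kappa\binom{k-2}{n-1}2^{1-k}.
\]
With probability at least $\frac12$ we have $|n-k/2|\le C\sqrt k$. So $f_k\ge c/\sqrt k$ and $Q_k^+(0,0)\ge c\nu^kk^{-3/2}$.

Finally we impose the barrier. Let $j\le k/2$ and $X=K+j\log\nu$. By \eqref{eq:ballot}, the part of $Q_k^+(0,0)$ with $x_j>X$ is at most
\[
C\nu^{k-j}k^{-3/2}\int_X^\infty(1+y)Q_j^+(0,y)\,dy\le C_\theta\,\nu^kk^{-3/2}e^{-\theta X+C\theta^2j}.
\]
Here we used \eqref{eq:mgf} and the bound $1+y\le C_\theta e^{2\theta y-\theta X}$ for $y>X$. Fix a small $\theta$, sum over $j$, and treat $j>k/2$ by symmetry. For large $K$ the total is at most half of the lower bound on $Q_k^+(0,0)$. \qed

\subsection{The critical kernel: Proof of Lemma \ref{lem:crit}}

Here $\kappa=0$, $\chi=\frac12$ and $\rho^2=1-m^{-2}$. For bounded functions $\phi$ on $[0,1]\times\{\pm\}$, define
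\[
(\mathsf T_\vep\phi)(u,\sigma)=\int_0^1\rho^{\mathbf 1\{\sigma'\ne\sigma\}}\phi(u',\sigma')\,du',\qquad \sigma'=\sgn(e^\vep u'-u).
\]
Put $\vep^{(j)}=\log(X_{j+1}/X_j)$ and substitute $x_j=z+X_ju_j$ in \eqref{eq:Q}. For $k\ge3$ this gives
\begin{equation}\label{eq:T}
Q_J(x,y)\asymp(m/2)^k\prod_{j=1}^{k-1}X_j\int_0^1(\mathsf T_{\vep^{(1)}}\cdots\mathsf T_{\vep^{(k-2)}}1)(u,+)\,du.
\end{equation}
The cases $k\le2$ are trivial.

\emph{The eigenfunctions.} Let $w=1/(2a)$, so that $\tanh w=1/m$, and put $\lambda=2a/m$. Then $\rho\cosh w=1$ and $\rho\sinh w=1/m$, which yields
\[
\sinh(wu)+\rho\sinh(w(1-u))=\cosh(wu)/m.
\]
Define
\begin{align*}
f(u,-)&=\cosh(wu),& f(u,+)&=\cosh(w(1-u)),\\
l(u,+)&=\sinh(wu),& l(u,-)&=\sinh(w(1-u)).
\end{align*}
The identity shows that $\mathsf T_0f=\lambda f$. With $\langle\cdot,\cdot\rangle$ denoting integration over $u$ and summation over $\sigma$, it also shows that
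\[
\langle l,\mathsf T_\vep\phi\rangle=\frac1m\int_0^1\!\!\int_0^1f(u,-\sigma')\phi(u',\sigma')\,du\,du'.
\]
In particular, $\langle l,\mathsf T_0\phi\rangle=\lambda\langle l,\phi\rangle$. Passing from $0$ to $\vep$ changes $\sigma'$ only where $|u-u'|\le C|\vep|$. There $f(u,-)f(u',+)-f(u,+)f(u',-)=O(\vep)$. So the first-order term cancels:
\begin{equation}\label{eq:cancel}
\langle l,(\mathsf T_\vep-\mathsf T_0)f\rangle=O(\vep^2).
\end{equation}

\emph{The perturbation.} Put $P\phi=\mathsf T_0(f\phi)/(\lambda f)$ and $P_j\phi=\mathsf T_{\vep^{(j)}}(f\phi)/(\lambda f)$. Then $P$ is a Markov operator, and its invariant law $\Pi$ has density proportional to $lf$. In the supremum norm $\|P_j-P\|\le C|\vep^{(j)}|$, and \eqref{eq:cancel} gives $\Pi P_j1=1+O((\vep^{(j)})^2)$.

From any state, the law after two steps of $P$ has density at least $cu$ at $(u,+)$. So $\osc(P^2\phi)\le(1-c)\osc(\phi)$, where $\osc=\sup-\inf$. The seminorm $\|\phi\|_*=\sum_{i\ge0}\osc(P^i\phi)$ thus satisfies $\osc(\phi)\le\|\phi\|_*\le C\osc(\phi)$ and $\|P\phi\|_*\le(1-c)\|\phi\|_*$.

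Let $\phi_{k-1}=1$ and $\phi_j=P_j\phi_{j+1}$. Put $a_j=\Pi\phi_j$ and $b_j=\|\phi_j\|_*/a_j$. Splitting $\phi_{j+1}$ into its mean and a remainder bounded by $a_{j+1}b_{j+1}$, we get
\begin{align*}
a_j/a_{j+1}&=1+O\big((\vep^{(j)})^2+|\vep^{(j)}|b_{j+1}\big),\\
\|\phi_j\|_*/a_{j+1}&\le(1-c)b_{j+1}+C|\vep^{(j)}|(1+b_{j+1}).
\end{align*}
If $\vep_1$ is small, downward induction gives $b_j\le\frac12$ and $b_j\le(1-c/2)b_{j+1}+C|\vep^{(j)}|$. Hence $\sum_jb_j^2\le C\vep_1$. By Cauchy--Schwarz, $\sum_j|\log(a_j/a_{j+1})|\le C\vep_1$, so $\phi_1\asymp1$. Since $f\asymp1$, the integral in \eqref{eq:T} has order $\lambda^k$. As $m\lambda/2=a$, the lemma follows. \qed

\subsection{The critical barriers: Proof of Lemma \ref{lem:bar}}\label{app:bar}

For large $K$, the function $g(y)-\log(ay)$ increases to infinity on $[K,\infty)$. So the recursion has a unique solution, which is increasing. The formula for $Z_j$ follows by telescoping.

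Write $y=Y_j$ and $\Delta=Y_j-Y_{j-1}$. Since $\frac14\le g'\le1$, we have $\Delta\asymp\log y$, and then $\Delta=2\log(ay)+O(1/y)$. The two series are therefore at most $C\int_K^\infty dy/(y\log^2y)$ and $C\int_K^\infty y^{-2}\log y\,dy$. Both are small for large $K$.

Let $\Phi(y)=\frac1{2a}\li(ay)-\frac12\log\log y$, so that $\ell_t=2\Phi(L)$. Taylor expansion at $y$ gives
\begin{align*}
\int_{y-\Delta}^y\frac{dz}{2\log(az)}&=\frac{\Delta}{2\log(ay)}+\frac{\Delta^2}{4y\log^2(ay)}+O\Big(\frac{\log y}{y^2}\Big)=1+\frac1y+O\Big(\frac1{y\log y}\Big),\\
\tfrac12\log\log y-\tfrac12\log\log(y-\Delta)&=\frac1y+O\Big(\frac1{y\log y}\Big).
\end{align*}
Thus $\Phi(Y_j)-\Phi(Y_{j-1})=1+O(1/(Y_j\log Y_j))$. The errors are summable, so $\Phi(Y_h)=h+O_K(1)$. Finally, $L-Y_h=O(\log L)$, and $\Phi'=O(1/\log L)$ on $[Y_h,L]$. Hence $\Phi(L)=\Phi(Y_h)+O(1)$. \qed

\end{document}
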